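\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}

\begin{document}

\title[Hyperbolicity of Fano schemes]{The algebraic and arithmetic hyperbolicity threshold\\ for Fano schemes of generic complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\P^n$ be a very general complete intersection having an equation of degree at least $4$, and let $F_r(X)$ be its scheme of $r$-planes, $r\geqslant1$. If $X$ contains an $(r+1)$-plane, then $F_r(X)$ contains rational curves. We prove that this is the only obstruction: otherwise $F_r(X)$ is algebraically hyperbolic, all its subvarieties are of general type, and it has finitely many points over every finitely generated field of definition of the equations. For lines on a hypersurface of degree $d\geqslant4$, the exact range is $6n<d^2+3d+14$.

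In a larger range, which for lines on a hypersurface is $4n<(d+1)^2$, we prove Lang's geometric and arithmetic conjectures for $F_r(X)$. The exceptional set consists of the $r$-planes that lie in an $(r+1)$-plane of $X$.
\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{10cm}\small
\centerline{\bf Table of contents}\smallskip
1.~Introduction\\
2.~Universal Fano scheme and statements\\
3.~Slopes of the coefficient vector fields\\
4.~Subvarieties and rational points\\
5.~Appendix: two numerical inequalities
\end{minipage}
\end{center}

\section*{\S1.~Introduction}

Conjectures of Lang \cite{Lang} and Demailly \cite{Dem} predict that three properties of a complex projective variety $Y$ are equivalent. The first is that all subvarieties of $Y$ are of general type. The second, \emph{algebraic hyperbolicity}, is that $2g(C)-2\geqslant\varepsilon\deg C$ for some $\varepsilon>0$ and all irreducible curves $C\subset Y$, where $g$ is the geometric genus. The third is that $Y$ has finitely many points over every finitely generated field of definition. When $Y$ is merely of general type, they should hold outside a proper closed subset.

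For a very general hypersurface of degree $d$ in $\P^n$, the geometric side has been studied since the work of Clemens \cite{Cle}, Ein \cite{Ein} and Voisin \cite{Voi}. Lines exist for $d\leqslant2n-3$, and Yeong \cite{Yeo} proved algebraic hyperbolicity for $d\geqslant2n-2$, $n\geqslant5$. A recent preprint \cite{KHC} obtains Kobayashi hyperbolicity of almost every hypersurface in these degrees. Following Clemens and Ran \cite{CR} and Riedl and Yang \cite{RY}, Coskun and Riedl \cite{CoR} proved algebraic hyperbolicity outside the lines for $d\geqslant(3n+2)/2$.

The same questions arise for the Fano scheme $F_r(X)$ of $r$-planes in a complete intersection $X$. It may be of general type even when $X$ is rationally connected. For a hypersurface, $F_1(X)$ has ample canonical bundle as soon as $d$ exceeds about $\sqrt{2n}$. Rational curves in $F_1(X)$ sweep out rational ruled surfaces in $X$, so their absence is a first case of the problem of excluding rational surfaces from Fano hypersurfaces \cite{BS}. Riedl and Yang \cite{RY} showed that $F_1(X)$ contains no rational curve when $X$ is very general and $6n\leqslant d^2+3d+6$. Planes, and with them pencils of lines, appear only when $6n\geqslant d^2+3d+14$.

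We determine here the exact threshold for all three properties, for every $r\geqslant1$, and for every complete intersection having an equation of degree at least $4$. We also identify Lang's exceptional set in a larger range.

As in \cite{Cle,Ein,Voi}, we use vector fields that move the coefficients of the equations. Their pole order is one. We show that it can be counted as one half unless the moving $r$-plane lies in a distinguished $(r+1)$-plane of small degree. This is analogous to the associated line of Clemens and Ran \cite{CR}. We do not classify the resulting linear sections of $X$. It suffices that the equations do not vanish on the $(r+1)$-plane, which forces a symmetric power to have a large slope. The adjunction formula on a flag variety then gives the required inequality.

\section*{\S2.~Universal Fano scheme and statements}

\subsection*{Notation}
Fix integers $1\leqslant r<n$ and degrees
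\[
d=d_1\geqslant d_2\geqslant\cdots\geqslant d_c\geqslant2,\qquad d\geqslant4.
\]
Let $V=\C^{n+1}$ and $S_j=\Sym^jV^*$. Systems of equations $f=(f_1,\dots,f_c)$ are parametrized by the projective space $P$ of lines in $\bigoplus_iS_{d_i}$. Put $\nu=\dim P$. We call $X=\{f=0\}\subset\P^n$ \emph{generic} if the coefficients of $f$ are algebraically independent over $\Q$. A very general system has this property.

Set
\[
b_i=\binom{d_i+r}{r},\quad q_i=\binom{d_i+r}{r+1},\quad
b=\sum_i b_i,\quad q=\sum_i q_i,\quad s=n-r-1,
\]
and
\[
m=(r+1)(s+1)-b,\qquad \kappa=q-n-1,\qquad \delta=(r+2)s-b-q.
\]
Thus $m$ and $\delta$ are the expected dimensions of $F_r(X)$ and $F_{r+1}(X)$. Directly from the definitions:
\begin{equation}\label{ident}
\kappa+s=q-r-2,\qquad m-\kappa=\delta+2r+3.
\end{equation}

We use the following theorem of Debarre and Manivel \cite[Th\'eor\`eme 2.1]{DM}. For a general complete intersection having an equation of degree at least $3$, each Fano scheme is empty if its expected dimension is negative, and is otherwise nonempty and smooth of the expected dimension. In particular, a generic $X$ contains an $(r+1)$-plane if and only if $\delta\geqslant0$. We assume throughout that $m\geqslant0$.

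\subsection*{Coefficient vector fields}
Let $G$ be the Grassmannian of $r$-planes, $U\subset V\otimes\cO_G$ its tautological bundle, and $H=c_1(U^*)$ the Pl\"ucker class. The linear forms and the systems of equations that vanish on an $r$-plane form the bundles
\[
R=(V/U)^*,\qquad
M=\bigoplus_i\ker\big(S_{d_i}\otimes\cO_G\to\Sym^{d_i}U^*\big).
\]
The ideal of a linear space is generated by linear forms, so multiplication is a surjection
\begin{equation}\label{mult}
R\otimes\bigoplus_iS_{d_i-1}\longrightarrow M.
\end{equation}

The \emph{universal Fano scheme}
\[
\cF=\{(\Lambda,[f])\in G\times P:\ f|_\Lambda=0\}
\]
is the bundle of lines in $M$. It is smooth of dimension $\nu+m$. Let $A$ be the pullback of $\cO_P(1)$. The relative tangent bundle $T_{\cF/G}$ is a quotient of $M\otimes A$. Its sections move the equations and leave the plane fixed. By adjunction,
\begin{equation}\label{canon}
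K_{\cF/P}=\kappa H+b\,c_1(A).
\end{equation}

We also need the variety
\[
\cF'=\{(\Lambda\subset\Pi,[f]):\ \dim\Pi=r+1,\ f|_\Lambda=0\}.
\]
No condition is imposed on $f|_\Pi$. Let $W\supset U$ be the tautological bundle of rank $r+2$, and let $L=W/U$. Then $\cF'\to\cF$ is a $\P^s$-bundle, with
\begin{equation}\label{flag}
T_{\cF'/\cF}=L^*\otimes(V/W).
\end{equation}
At the same time, $\cF'$ is the bundle of lines in $M$ over the flag variety $G'=\{\Lambda\subset\Pi\}$.

Let $\Sigma\subset\cF$ be the image of the closed subset $\{f|_\Pi=0\}$ of $\cF'$. Its fibre $\Sigma(X)\subset F_r(X)$ is the set of $r$-planes contained in some $(r+1)$-plane of $X$.

\subsection*{The two theorems}
Subvarieties are understood to be irreducible and of positive dimension.

\begin{theorem}\label{main}
For generic $X$, the following are equivalent.
\begin{enumerate}
\item[(i)] $X$ contains no $(r+1)$-plane, that is,
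\[
(r+2)(n-r-1)<\sum_{i=1}^c\binom{d_i+r+1}{r+1}.
\]
\item[(ii)] $F_r(X)$ contains no rational curve.
\item[(iii)] $F_r(X)$ is algebraically hyperbolic.
\item[(iv)] Every subvariety of $F_r(X)$ is of general type.
\item[(v)] For every finitely generated field $K\subset\C$ containing the coefficients of $f$, only finitely many $r$-planes of $X$ are defined over $K$.
\end{enumerate}
\end{theorem}

This will follow from a statement that allows $(r+1)$-planes. Put
\[
\varepsilon=\frac1{2+(r+2)m}.
\]

\begin{theorem}\label{second}
Let $X$ be generic and suppose that $2\kappa\geqslant m$. Then $\dim\Sigma(X)<m$, and the following hold.
\begin{enumerate}
\item[(a)] If $Z$ is a resolution of a subvariety of $F_r(X)$ not contained in $\Sigma(X)$, then $K_Z-\varepsilon H$ is pseudo-effective. In particular $Z$ is of general type, and every irreducible curve $C\not\subset\Sigma(X)$ satisfies $2g(C)-2\geqslant\varepsilon\,H\cdot C$.
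\item[(b)] If $2\kappa>m$, then $F_r(X)\setminus\Sigma(X)$ has finitely many $K$-points for every field $K$ as in {\rm(v)}.
\end{enumerate}
\end{theorem}

\subsection*{Comments}
The set $\Sigma(X)$ is a union of projective spaces of dimension $r+1$. In the range of Theorem~\ref{second}, it is therefore exactly the union of the subvarieties that are not of general type.

For lines on a hypersurface, $2\kappa-m=(d+1)^2-4n$. The expected dimension of the family of quadric surfaces in $X$ is $4n-3-(d+1)^2$. Since a square is $0$ or $1$ modulo $4$, part (a) covers precisely the range in which this expected dimension is negative.

The assumption $d\geqslant4$ cannot be dropped. A generic cubic fourfold contains no plane, but its variety of lines has trivial canonical bundle. We do not prove Kobayashi hyperbolicity. Also, the fields in (v) have positive transcendence degree, so nothing is asserted over number fields.

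\subsection*{Organization}
Section~3 proves one degree inequality. Section~4 applies it first to subvarieties and then to rational points. The two elementary estimates that use $d\geqslant4$ are in the appendix.

\section*{\S3.~Slopes of the coefficient vector fields}

\subsection*{Conventions on slopes}
Let $Z$ be a smooth complex projective variety and $\alpha$ a movable curve class on it. For a torsion-free sheaf $E$, put $\deg E=c_1(E)\cdot\alpha$. Effective divisors have nonnegative degree. Degrees do not depend on subsets of codimension at least two, and we discard such subsets freely. Rational maps to projective varieties are then morphisms, and torsion-free sheaves are vector bundles.

Harder--Narasimhan filtrations exist for these degrees, and the reflexive tensor product of semistable sheaves is semistable \cite{CP,GKP}. The \emph{slopes} of $E$ are those of its Harder--Narasimhan factors, each repeated according to its rank. If they are $\tau_0,\dots,\tau_l$, the slopes of $\Sym^kE$ are the sums $\sum j_a\tau_a$ with $j_a\geqslant0$ and $\sum j_a=k$.

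Call a torsion-free sheaf $N$ a \emph{generic quotient} of $E$ if there is a generically surjective map $E\to N$. If $E$ is semistable of slope $\mu$, then $\deg N\geqslant\mu\rk N$. In general, a filtration of $E$ induces one of $N$ by the saturations of the images. Each graded piece of $N$ is a generic quotient of the corresponding piece of $E$. Hence, for every real $t$,
\begin{equation}\label{slopes}
\deg N\geqslant-t\rk N-\sum_{\mu}\max(0,-t-\mu),
\end{equation}
where $\mu$ runs through the slopes of $E$.

We omit pullback symbols when the map is clear.

\begin{lemma}\label{reduce}
Let $\cY$ be $\cF$ or $\cF'$, and let $Z\dashrightarrow\cY$ be a rational map. Let $t,w\geqslant0$. If all generic quotients $N$ of $M$ on $Z$ satisfy
\[
\deg N\geqslant-t\rk N-w,
\]
then so do all generic quotients of $T_\cY$.
\end{lemma}

\begin{proof}
Let $N$ be a generic quotient of $T_\cY$, and let $N_1$ be the saturation of the image of $M\otimes A$. Some section of $A$ does not vanish identically on $Z$, so $N_1$ is a generic quotient of $M$. The sheaf $N/N_1$ is a generic quotient of $T_G$ or $T_{G'}$. These bundles are globally generated, so $\deg(N/N_1)\geqslant0$. Adding degrees gives the claim.
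\end{proof}

\subsection*{Transverse directions}
Let $\gamma:Z\dashrightarrow\cF$ be a rational map. Given an integer $e$ with $0\leqslant e\leqslant m$ and a real number $\Delta$, we say that $\gamma$ is \emph{of type $(e,\Delta)$} if the following condition holds.

\begin{quote}
For $\gamma$ itself ($\cY=\cF$), and for each rational lift $Z\dashrightarrow\cF'$ of $\gamma$ ($\cY=\cF'$), there is a generically injective map $\Theta\to T_\cY$ on $Z$, where $\Theta$ is a bundle with
\[
\rk\Theta=\nu+e,\qquad\deg\Theta=\deg T_P-\Delta.
\]
\end{quote}

The cokernel modulo torsion is then a generic quotient $N$ of $T_\cY$, and
\begin{equation}\label{adj}
\Delta\geqslant\deg K_{\cY/P}+\deg N.
\end{equation}
Its rank is $m-e$ when $\cY=\cF$, and $m-e+s$ when $\cY=\cF'$.

\begin{proposition}
Let $\gamma$ be of type $(e,\Delta)$, with image not contained in $\Sigma$. Put $h=H\cdot\alpha$ and $a=\deg A$. If $2\kappa>m-e$, then
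\[
\varepsilon h\leqslant\Delta+q_1a.
\]
\end{proposition}

The rest of this section is the proof. Put $\rho=m-e$, so that $2\kappa-\rho\geqslant1$. Note that $h,a\geqslant0$.

\subsection*{First case: all slopes of $R$ are at least $-h/2$}
By \eqref{mult}, every generic quotient of $M$ has slope at least $-h/2$. Lemma~\ref{reduce}, together with \eqref{canon} and \eqref{adj}, gives
\[
\Delta\geqslant\kappa h-\rho h/2\geqslant h/2.
\]
This proves the proposition in the first case.

\subsection*{Second case: the distinguished $(r+1)$-plane}
Suppose that the last Harder--Narasimhan quotient of $R$ has slope less than $-h/2$. The sheaf $R$ has degree $-h$ and is contained in the trivial bundle $V^*\otimes\cO_Z$. Its subsheaves thus have degree at most $0$, and its torsion-free quotients have degree at least $-h$. The last quotient must therefore have rank one.

Let $R_1$ be its kernel. The inclusions $R_1\subset R\subset V^*\otimes\cO_Z$ define a rational lift $Z\dashrightarrow\cF'$ for which $R_1=(V/W)^*$ and $R/R_1=L^*$. Write
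\[
p=\deg W^*=-\deg R_1,\qquad u=h-2p.
\]
Then $\deg L=h-p$, $p\geqslant0$ and $u>0$.

The least slope of $R$ is $p-h=-(h+u)/2$. Repeating the argument of the first case on $\cF$, we obtain
\begin{equation}\label{first}
\Delta\geqslant\kappa h-\frac{\rho(h+u)}2\geqslant\frac{h-\rho u}2.
\end{equation}
It remains to bound $u$, and for this we work on $\cF'$.

\subsection*{Restricting the equations}
Restriction to the distinguished plane gives an exact sequence
\[
0\longrightarrow M_1\longrightarrow M\longrightarrow\bigoplus_iE_i\longrightarrow0,
\qquad E_i=L^*\otimes\Sym^{d_i-1}W^*.
\]
Here $E_i$ has rank $q_i$, and $M_1$ is a quotient of a sum of copies of $R_1$. As before, every torsion-free quotient of $R_1$ has degree at least $-p$. Hence every generic quotient of $M_1$ has slope at least $-p$.

The bundle $W^*$ is globally generated. Denote its slopes by
\[
\tau_0\geqslant\tau_1\geqslant\cdots\geqslant\tau_{r+1}\geqslant0.
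\]
The slopes of $E_i$ are then
\[
\mu_j=p-h+\sum_{l=0}^{r+1}j_l\tau_l,\qquad |j|=d_i-1.
\]
Since $\gamma(Z)\not\subset\Sigma$, some equation $f_i$ does not vanish identically on the distinguished plane. It defines a nonzero map $A^{-1}\to E_i$. Therefore $-a\leqslant p-h+(d_i-1)\tau_0$, and so
\begin{equation}\label{large}
(d-1)\tau_0\geqslant h-p-a\geqslant u-a.
\end{equation}

We now estimate the sum in \eqref{slopes} with $t=p$. For every $i$, each slope of $E_i$ satisfies $-p-\mu_j\leqslant u$. For $E_1$, inequality \eqref{large} improves this to
\[
\max(0,-p-\mu_j)\leqslant\max(0,u-j_0\tau_0)
\leqslant\Big(1-\frac{j_0}{d-1}\Big)u+a.
\]
By symmetry, the mean of $j_0$ over the $q_1$ multi-indices of length $d-1$ is $(d-1)/(r+2)$. It follows that every generic quotient $N$ of $M$ satisfies
\begin{equation}\label{loss}
\deg N\geqslant-p\rk N-\Big(q-\frac{q_1}{r+2}\Big)u-q_1a.
\end{equation}
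By Lemma~\ref{reduce}, the same holds for generic quotients of $T_{\cF'}$.

\subsection*{Adjunction on the flag variety}
By \eqref{flag}, the bundle $T_{\cF'/\cF}$ has degree $p-s(h-p)$ on $Z$. With \eqref{canon}, this gives
\[
\deg K_{\cF'/P}\geqslant\kappa h+s(h-p)-p.
\]
Apply \eqref{adj} on $\cF'$, where $\rk N=\rho+s$, and use \eqref{loss}:
\[
\Delta+q_1a\geqslant\kappa h+s(h-p)-p-(\rho+s)p-\Big(q-\frac{q_1}{r+2}\Big)u.
\]
After substituting $h=u+2p$ and $\kappa+s=q-r-2$, this becomes
\begin{equation}\label{key}
\Delta+q_1a\geqslant(2\kappa-\rho-1)\,p+\frac{q_1-(r+2)^2}{r+2}\,u.
\end{equation}
The first term on the right is nonnegative. By Lemma~\ref{numone} of the appendix, $q_1-(r+2)^2$ is a positive integer. Thus $u\leqslant(r+2)(\Delta+q_1a)$, and \eqref{first} yields
\[
h\leqslant2\Delta+\rho u\leqslant\big(2+(r+2)m\big)(\Delta+q_1a).
\]
The proposition is proved.\qed

\section*{\S4.~Subvarieties and rational points}

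\subsection*{Deforming a subvariety with the equations}

\begin{lemma}\label{geom}
Let $X$ be generic, let $Z$ be smooth and projective of dimension $e$, and let $\gamma:Z\to F_r(X)\subset\cF$ be generically finite onto its image. For every movable class $\alpha$, the map $\gamma$ is of type $(e,K_Z\cdot\alpha)$.
\end{lemma}

\begin{proof}
Let $\psi:Z\dashrightarrow\cY$ be $\gamma$ or one of its lifts. It is a morphism on an open set $Z^\circ$ whose complement has codimension at least two.

The data $(f,Z,Z^\circ,\psi)$ are defined over a finitely generated subfield of $\C$. Spreading them out gives an integral $\Q$-variety $T$ with a map $T\to P$, a smooth projective family $\mathcal Z\to T$, an open subset $\mathcal Z^\circ$, and a morphism $\Psi:\mathcal Z^\circ\to\cY$ over $P$. The original data form the fibre at a complex point $t$ lying over the generic point of $T$. Since $X$ is generic, $T\to P$ is dominant, hence smooth at $t$.

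Choose a subspace of $T_{T,t}$ that maps isomorphically onto $T_{P,[f]}$. Let $\Theta$ be its inverse image in $T_{\mathcal Z}|_{Z^\circ}$. There is an exact sequence
\[
0\longrightarrow T_{Z^\circ}\longrightarrow\Theta\longrightarrow
T_{P,[f]}\otimes\cO_{Z^\circ}\longrightarrow0.
\]
So $\Theta$ has rank $\nu+e$ and degree $-K_Z\cdot\alpha$, while $T_P$ is trivial on $Z$. The map $d\Psi:\Theta\to\psi^*T_\cY$ is generically injective, because it is so on $T_{Z^\circ}$ and induces the identity on $T_{P,[f]}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}{\rm(a)}]
If $\Sigma(X)$ is nonempty, then \eqref{ident} and $\kappa\geqslant0$ give
\[
\dim\Sigma(X)\leqslant\delta+r+1=m-\kappa-r-2<m.
\]
Now let $Z$ be as in (a), of dimension $e\geqslant1$. Then $2\kappa>m-e$, and $A$ is trivial on $Z$. By Lemma~\ref{geom} and the proposition,
\[
(K_Z-\varepsilon H)\cdot\alpha\geqslant0
\]
for every movable class $\alpha$. On a smooth projective variety, this is equivalent to pseudo-effectivity \cite{BDPP}. Since $H$ is big on $Z$, so is $K_Z$.
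\end{proof}

\subsection*{Bounding heights}
We prove Theorem~\ref{second}(b) by the usual two steps over function fields, a height bound followed by rigidity; compare \cite{Nog}. Assume $2\kappa>m$.

Let $k$ be the algebraic closure of $\Q$ in $K$. Extending the constants of the regular extension $K/k$ to $\C$, we embed $K$ in the function field of a smooth complex projective variety $B$. The images of the coefficients of $f$ are algebraically independent over the constants. After blowing up $B$, they define a surjective morphism $\varphi:B\to P$. It suffices to show that there are finitely many rational maps
\[
\gamma:B\dashrightarrow\cF\quad\text{over }P,\qquad\gamma(B)\not\subset\Sigma.
\]
We call them \emph{admissible sections}.

The differential $d\varphi$ has a rational right inverse. Choose an effective divisor $D$ for which it becomes a morphism
\[
\Theta:=\varphi^*T_P\otimes\cO_B(-D)\longrightarrow T_B.
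\]
Composing with the differential of $\gamma$, or of any lift of $\gamma$, gives a generically injective map to the pullback of $T_\cY$. So every admissible section is of type $(0,\nu D\cdot\alpha)$. The proposition gives
\begin{equation}\label{height}
\varepsilon\,\gamma^*H\cdot\alpha\leqslant
\big(\nu D+q_1\varphi^*c_1(\cO_P(1))\big)\cdot\alpha.
\end{equation}
The right side does not depend on $\gamma$.

Embed $B$ in a projective space, and take for $\alpha$ the class of a linear curve section. By \eqref{height}, the degree of $\gamma^*H$ is bounded by an integer $h_0$. The divisor of a nonzero Pl\"ucker coordinate of $\gamma$ is contained, with multiplicities, in the divisor of a nonzero section of $\cO_B(h_0)$. To see this, take cones over its components from a general vertex. Hence the Pl\"ucker coordinates of every admissible section can be chosen in the fixed finite-dimensional space $H^0(B,\cO_B(h_0))$.

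The tuples of sections that represent admissible sections form a quasi-affine variety $\Omega$. Indeed, the Pl\"ucker relations and the condition $f|_\Lambda=0$ are closed. Among the tuples satisfying them, those that are nonzero and do not map $B$ into $\Sigma$ form an open set.

\subsection*{Rigidity}
Suppose that there are infinitely many admissible sections. Some irreducible component of $\Omega$ then contains two tuples representing different sections. Join them by an irreducible curve in $\Omega$, with smooth projective model $C$. We obtain a rational map
\[
\Gamma:B\times C\dashrightarrow\cF
\]
over $P$, whose image is not contained in $\Sigma$.

The proof of \eqref{height} applies to $B\times C$, with the divisor $D\times C$. Take for $\alpha$ the movable class of $\{x\}\times C$. The right side of \eqref{height} is then zero, so $\Gamma^*H\cdot\alpha=0$. For general $x\in B$, the curve $\{x\}\times C$ avoids the indeterminacy locus of $\Gamma$. As $H$ is ample on $G$, this curve maps to a single point of $G$. The two chosen sections thus agree at a general point of $B$, a contradiction. This proves Theorem~\ref{second}(b).\qed

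\subsection*{Proof of Theorem~\ref{main}}
Suppose that $X$ contains an $(r+1)$-plane. It is defined over some finitely generated field $K$ containing the coefficients of $f$. Its hyperplanes form a copy of $\P^{r+1}_K$ in $F_r(X)$, and each of (ii)--(v) fails.

Conversely, assume (i). Then $\Sigma(X)$ is empty, and Lemma~\ref{numtwo} below gives $2\kappa>m$. Properties (ii)--(v) all follow from Theorem~\ref{second}.\qed

\section*{\S5.~Appendix: two numerical inequalities}

\begin{lemma}\label{numone}
If $d\geqslant4$ and $r\geqslant1$, then $q_1>(r+2)^2$.
\end{lemma}

\begin{proof}
We have
\[
q_1-(r+2)^2\geqslant\binom{r+4}{3}-(r+2)^2=\frac{r(r+1)(r+2)}6>0.\qedhere
\]
\end{proof}

\begin{lemma}\label{numtwo}
If $d\geqslant4$, $r\geqslant1$ and $\delta<0$, then $2\kappa>m$.
\end{lemma}

\begin{proof}
By \eqref{ident}, $2\kappa-m=q-s-\delta-3r-5$. Since $(r+2)s=\delta+b+q$ and $(r+1)q_i=d_ib_i$, we obtain
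\begin{equation}\label{num}
(r+2)(2\kappa-m)=\sum_i(d_i-1)b_i+(r+3)|\delta|-(r+2)(3r+5).
\end{equation}
If $r\geqslant2$, the first term of the sum is enough:
\[
(d-1)b_1\geqslant3\binom{r+4}{4}\geqslant\frac{15}{4}(r+1)(r+2)>(r+2)(3r+5).
\]
If $r=1$, the right side of \eqref{num} is
\[
\sum_i(d_i^2-1)+4|\delta|-24.
\]
This is positive when $\sum_i(d_i^2-1)\geqslant21$. The only other multidegrees are $(4)$ and $(4,2)$, for which $b+q$ equals $15$ and $21$ respectively. In both cases $\delta=3s-b-q$ is divisible by $3$. Hence $|\delta|\geqslant3$, and the expression is at least $15+12-24>0$.
\end{proof}

\end{document}
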